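\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Surf}{\mathbf{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\GH}{\mathcal{GH}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Mid}{Mid}
\DeclareMathOperator{\Hor}{Hor}

\begin{document}

\title[Mess's mixed boundary problem]{Earthquakes, lambda lengths, and\\
Mess's mixed boundary problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
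The convex core of a globally hyperbolic anti-de Sitter $3$-manifold has two
boundary components, each carrying a hyperbolic metric and a bending
lamination. Mess asked whether the metric on the future component and the
lamination on the past component determine the manifold. We prove that they
do. We also show that a metric and a lamination occur together if and only if
the metric strictly dominates the lamination.

The main step is a theorem on Teichm\"uller space: in any system of shear
coordinates, the differential of an earthquake never has the eigenvalue~$-1$.
Its proof combines an area inequality for relative lambda lengths with a
tropical degeneration.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Overview of the main results}

Let $\Surf$ be a closed oriented surface of genus at least~$2$. A maximal
globally hyperbolic anti-de Sitter structure on $\Surf\times\RR$ has a convex
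core, bounded by two pleated surfaces. They carry hyperbolic metrics $m_\pm$
and bending laminations~$L_\pm$, where the sign $+$ refers to the future.
G.~Mess~\cite{mess} asked which of these data determine the spacetime. This
paper settles the \emph{mixed} case of his question, in which one prescribes
$m_+$ and~$L_-$.

Our relative lambda lengths come from the work of S.~Fomin and D.~Thurston~\cite{ft} on cluster
algebras. They divide one system of lambda lengths by another, which is either
hyperbolic or tropical. Each system depends on a choice of lifts, but the
quotient does not, and a lamination enters it through rescaling factors. We
use the first kind of quotient. For two metrics related by an earthquake, it
factors on each plaque, and its first variation gives a definite
quadratic form. A rescaled trace, which resembles the second kind, describes
the two ends of an earthquake path.

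We prove the following.
\begin{enumerate}
\item The pair $(m_+,L_-)$ determines the spacetime.
\item A pair $(m,L)$ occurs if and only if $i(K,L)<\ell_K(m)$ for every nonzero
measured lamination~$K$. The resulting parametrization is a homeomorphism,
and a $C^1$ diffeomorphism when $L$ is fixed.
\item In the shear coordinates of any maximal lamination, the differential of
an earthquake turns by less than a half-turn. Along a complete generic
earthquake path it turns by exactly a half-turn.
\end{enumerate}

\subsection*{Structure of the paper}

Section~\ref{sec:prelim} collects the results that we quote.
Section~\ref{sec:results} states our theorems; their proofs occupy the rest of
the paper.

Sections~\ref{sec:lambda} and~\ref{sec:area} treat relative lambda lengths.
Their outcome is that a closed loop made of two earthquakes has a return map
whose differential does not have the eigenvalue~$1$.
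Section~\ref{sec:tropical} shows that the differential of a long generic
earthquake tends to~$-I$. In Section~\ref{sec:rotation}, convexity of length
functions lets us combine these two facts and exclude the eigenvalue~$-1$.

Section~\ref{sec:midpoint} computes the differential of~$m_+$.
Section~\ref{sec:inequality}, the only one that uses Lorentzian geometry
directly, compares $m_+$ with~$L_-$. The proof is completed in
Section~\ref{sec:proof}.

\subsection*{Historical notes}

Mess's questions are discussed in~\cite{notes}. For the pair $(L_+,L_-)$,
existence was proved by F.~Bonsante and J.-M.~Schlenker~\cite{bs}, and
uniqueness recently by R.~Prosanov, Schlenker, and G.~Smith~\cite{pss}. Our
Theorem~\ref{th:one} is an infinitesimal counterpart of that uniqueness. It
serves here as a tool, and its proof does not use~\cite{pss}. For the pair
$(m_+,m_-)$, existence is due to B.~Diallo~\cite{diallo}, one of whose
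estimates we use; the hyperbolic analogue of that problem is solved
in~\cite{ds}. We know of no earlier solution of the mixed problem.

Several of our arguments have antecedents. The area inequality is related to
the integral formulas of Blaschke and of Minagawa and Rado for the rigidity of
convex surfaces. The monotonicity used in Section~\ref{sec:rotation} is
classical symplectic Sturm theory~\cite{arnold}. Proposition~\ref{pr:mid} is
modeled on a theorem of F.~Bonahon~\cite{bon98} about hyperbolic convex cores.
The weak inequality of Section~\ref{sec:inequality} can also be approached
through the foliation of~\cite{bbz} and the convergence theorem
of~\cite{belraouti}; we give a direct proof. Finally, the form of
Theorem~\ref{th:main} recalls N.~Tholozan's parametrization of dominating
pairs of representations~\cite{tholozan}.

\section{Earthquakes, shear coordinates, and convex cores}
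\label{sec:prelim}

Let $\Gamma=\pi_1(\Surf)$. We write $\T$ for the Teichm\"uller space, $N$ for
its dimension, and $\ML$ for the space of measured laminations. Weighted
multicurves are dense in~$\ML$. The length function of $L$ is~$\ell_L$, and
$i(\cdot,\cdot)$ is the intersection number. The left earthquake flow along
$L$ is denoted by $E_{tL}$, $t\in\RR$.

\begin{theorem}[\cite{thurston-eq,ker83,ker85,wolpert}]
\label{th:eq}
\leavevmode
\begin{itemize}
\item[(a)] The map $(g,L)\mapsto(g,E_Lg)$ is a homeomorphism
$\T\times\ML\to\T\times\T$.
\item[(b)] The flow $E_{tL}$ is real-analytic. It is the Hamiltonian flow
of~$\ell_L$ for a fixed multiple $\omega$ of the Weil--Petersson form. The maps
$\ell_L$ and $E_L$ and all their derivatives depend continuously on~$L$.
\item[(c)] We have $|\ell_K(E_{tL}g)-\ell_K(g)|\le|t|\,i(K,L)$, and
$\ell_K(E_{tL}g)/|t|\to i(K,L)$ as $t\to\pm\infty$.
\end{itemize}
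\end{theorem}

\begin{definition}[\emph{Shear coordinates} \cite{thurston-stretch,bon96}]
A \emph{plaque} of a geodesic lamination is the closure of a complementary
region of its lift to the universal cover. A lamination $\nu$ is
\emph{maximal} if its plaques are ideal triangles. The transverse cocycles of
such a~$\nu$, that is, its finitely additive signed transverse measures, form
an $N$-dimensional vector space~$\HH(\nu)$. A metric $g$ defines the cocycle
$\sigma_\nu(g)$ that records the shears between plaques.
\end{definition}

\begin{theorem}
\label{th:shear}
Let $\nu$ be a maximal lamination.
\begin{itemize}
\item[(a)] {\rm\cite{bon96,sb}} The map $\sigma_\nu$ is a real-analytic
diffeomorphism from $\T$ onto an open convex cone $C(\nu)\subset\HH(\nu)$, on
which $\omega$ has constant coefficients. Each $\beta\in\HH(\nu)$ has a length
function~$\ell_\beta$, which is linear in~$\sigma_\nu$ and has the constant
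Hamiltonian vector field~$\beta$. In particular, if $L$ is supported in~$\nu$,
then $E_{tL}$ is the translation by~$tL$.
\item[(b)] {\rm(\cite{theret}, \cite[Proposition~6.3]{mv}; cf.~\cite{bbfs})}
For every $K\in\ML$, the function $\ell_K$ is convex on~$C(\nu)$.
\item[(c)] {\rm\cite{thurston-stretch,papadopoulos}} We have
$\ell_K(sy)\le s\,\ell_K(y)$ for $y\in C(\nu)$ and $s\ge1$. The horocyclic
foliation defines a homogeneous homeomorphism $\Hor_\nu$ from $C(\nu)$ onto the
open dense set of measured laminations totally transverse to~$\nu$. If $g_n$
converges to the point $[\Hor_\nu(y)]$ of Thurston's boundary, then
$\sigma_\nu(g_n)$ tends to infinity and its direction tends to that of~$y$.
\end{itemize}
\end{theorem}

\begin{theorem}[Bonahon \cite{bon97a,bon97b}]
\label{th:tangent}
Let $L_n\to L$ in~$\ML$, with $L_n\ne L$. After passing to a subsequence, there
are positive numbers $\varepsilon_n\to0$, a maximal lamination $\nu$ containing
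the support of~$L$, and a nonzero $\beta\in\HH(\nu)$ such that
$(\ell_{L_n}-\ell_L)/\varepsilon_n\to\ell_\beta$ pointwise on~$\T$.
\end{theorem}

Bonahon works with paths in $\ML$ that have a tangent vector. To obtain the
form above, pass to a subsequence carried, together with~$L$, by one train
track. Let $\varepsilon_n$ be the norm of $L_n-L$ in the space of weights,
arrange for $(L_n-L)/\varepsilon_n$ to converge, and interpolate linearly.

Let $\GH$ be the space of maximal globally hyperbolic anti-de Sitter structures
on $\Surf\times\RR$, up to isotopy. In the Fuchsian case the convex core is a
totally geodesic surface, so that $m_+=m_-$ and $L_\pm=0$.

\begin{theorem}[Mess \cite{mess}; see {\cite[Section~1]{bs}}]
\label{th:mess}
The left and right holonomies $(g_l,g_r)$ identify $\GH$ with $\T\times\T$.
They satisfy
\[
g_l=E_{L_+}m_+=E_{-L_-}m_-,\qquad g_r=E_{-L_+}m_+=E_{L_-}m_- .
\]
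\end{theorem}

\begin{theorem}[Diallo {\cite[Proposition~5]{diallo}}]
\label{th:diallo}
Given a compact set $\mathcal K\subset\T$ and $\varepsilon>0$, there is a
constant $A$ such that, if $m_+\in\mathcal K$ and $\ell_{L_+}(m_+)\ge A$, then
$\ell_{L_+}(m_-)\le\varepsilon\,\ell_{L_+}(m_+)$.
\end{theorem}

\section{Main results}
\label{sec:results}

\begin{definition}[\emph{Domination}]
A metric $m\in\T$ \emph{strictly dominates} $L\in\ML$ if $i(K,L)<\ell_K(m)$ for
all nonzero $K\in\ML$. We denote the set of such pairs $(m,L)$ by~$\mathcal U$.
\end{definition}

The set $\mathcal U$ is open in $\T\times\ML$, since the projectivization of
$\ML$ is compact. It is connected, since it contains $(m,tL)$ for $0\le t\le1$
whenever it contains $(m,L)$.

\begin{theorem}
\label{th:main}
The map $(m_+,L_-)\colon\GH\to\T\times\ML$ is a homeomorphism
onto~$\mathcal U$. For each $L\in\ML$, the map $m_+$ is a $C^1$ diffeomorphism
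from the set of spacetimes with $L_-=L$ onto the set of metrics that strictly
dominate~$L$.
\end{theorem}

By Theorem~\ref{th:mess}, this can be restated in two-dimensional terms.

\begin{corollary}
Let $m\in\T$ and $L\in\ML$. The equation $E_{2L}E_{K}m=E_{-K}m$ has a solution
$K\in\ML$ if and only if $m$ strictly dominates~$L$. The solution is unique.
\end{corollary}

The infinitesimal statement behind Theorem~\ref{th:main} holds for arbitrary
earthquakes.

\begin{theorem}
\label{th:halfturn}
Let $\nu$ be a maximal lamination and let $L\in\ML$. At no point of $C(\nu)$
does the differential of $\sigma_\nu\circ E_L\circ\sigma_\nu^{-1}$ have the
eigenvalue~$-1$.
\end{theorem}

Theorem~\ref{th:halfturn} is proved in Section~\ref{sec:rotation}, and
Theorem~\ref{th:main} in Section~\ref{sec:proof}.

\section{Relative lambda lengths}
\label{sec:lambda}

Fix $\gamma\in\Gamma\setminus\{1\}$, with repelling and attracting fixed points
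$\gamma^-,\gamma^+\in\partial\Gamma$. For $g\in\T$, identify the universal
cover with the upper half-plane so that $\gamma$ acts by
$s\mapsto e^{\ell_\gamma(g)}s$ and a fixed auxiliary point of $\partial\Gamma$
lies at~$1$. Each $p\in\partial\Gamma\setminus\{\gamma^\pm\}$ then has a
coordinate $s_p\in\RR\setminus\{0\}$. A second metric $h$ gives
coordinates~$t_p$.

Let $v$ and $w$ be tangent vectors at $g$ and~$h$. A dot denotes the derivative
in the direction $(v,w)$. Put
\[
a_p=\dot s_p/s_p,\qquad b_p=\dot t_p/t_p,\qquad R_p=(a_p,b_p)\in\RR^2 .
\]
Then $R_{\gamma p}=R_p+\tau$, where $\tau=(d\ell_\gamma(v),d\ell_\gamma(w))$.

We need some standard facts about quasiconformal deformations~\cite{gl}. Both
$s_p$ and $a_p$ are jointly continuous in $(g,v,p)$. On compact subsets of
$\RR\setminus\{0\}$, the coordinate $t$ is a bi-H\"older function of~$s$, and
\begin{equation}
\label{eq:zygmund}
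|a_p-a_q|\le C\,|s_p-s_q|\log\bigl(2+|s_p-s_q|^{-1}\bigr),
\end{equation}
with $C$ locally uniform in $(g,v)$. The same estimate holds for $b$ and~$t$.

\begin{definition}[\emph{Relative lambda lengths}; cf.\ {\cite[Appendix~A]{ft}}]
Decorate each $p$ with the horocycle tangent to the axis of~$\gamma$. Up to a
constant factor, the lambda length~\cite{penner} of the geodesic $pq$ is then
\[
\lambda_g(p,q)=|s_p-s_q|\big/\sqrt{|s_ps_q|}.
\]
It is unchanged when $pq$ is translated by~$\gamma$. The \emph{relative lambda
length} is $\lambda_{g/h}=\lambda_g/\lambda_h$.
\end{definition}

Setting $x_{pq}=\dfrac{s_p+s_q}{s_p-s_q}$ and
$y_{pq}=\dfrac{t_p+t_q}{t_p-t_q}$, we have
\begin{equation}
\label{eq:dlog}
2\bigl(\log\lambda_{g/h}(p,q)\bigr)^{\boldsymbol\cdot}
=(a_p-a_q)\,x_{pq}-(b_p-b_q)\,y_{pq}.
\end{equation}

For the rest of this section, $L$ is a weighted multicurve with
$i(\gamma,L)>0$, and
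\[
h=E_Lg,\qquad w=dE_L(v).
\]
The ideal boundary $\partial P$ of a plaque $P$ contains neither $\gamma^-$
nor~$\gamma^+$. On $\partial P$ we have $t_p=(As_p+B)/(Cs_p+D)$, where
$AD-BC=1$ and the coefficients depend on $P$ and smoothly on~$g$. Put
\[
k(s)=\frac{(As+B)(Cs+D)}{s},\qquad W(s)=ACs^2-BD,\qquad c(s)=-\frac{W(s)}{s}.
\]
We write $k_P(p)$, $W_P(p)$, $c_P(p)$ for the values at $s=s_p$. Note that
$k_P(p)>0$, because $s_p$ and $t_p$ have the same sign. We order the plaques at
an ideal point $p$ from left to right in a half-plane model with $p=\infty$.

\begin{lemma}
\label{lem:plaque}
Let $p$ and $q$ be distinct points of $\partial P$.
\begin{itemize}
\item[(a)] $\lambda_{g/h}(p,q)^2=k_P(p)\,k_P(q)$, and
$y_{pq}=k_P(p)\,x_{pq}+c_P(p)$.
\item[(b)] If $P'$ follows $P$ at~$p$, across a leaf of weight~$\theta$, then
$k_{P'}(p)=e^\theta k_P(p)$.
\item[(c)] $W_P(p)>0$.
\end{itemize}
\end{lemma}

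\begin{proof}
Part (a) follows from $t_p-t_q=(s_p-s_q)/((Cs_p+D)(Cs_q+D))$.

Let $\epsilon$ be the sign of~$s_p$. As functions of~$q$, the quantities
$\epsilon x_{pq}$ and $\epsilon y_{pq}$ are orientation-preserving M\"obius
coordinates for $g$ and $h$ that send $p$ to~$\infty$. In these coordinates the
earthquake is affine on~$P$, with slope~$k_P(p)$. Crossing a vertical leaf from
left to right multiplies the slope by~$e^\theta$. This proves~(b).

Seen from~$P$, a left earthquake moves every point outside $\partial P$ strictly
in the positive direction. Hence
$\epsilon y_{pq}>\epsilon\,(k_P(p)x_{pq}+c_P(p))$ for $q\notin\partial P$. At
$q=\gamma^-$ we have $x_{pq}=y_{pq}=1$, and at $q=\gamma^+$ we have
$x_{pq}=y_{pq}=-1$. Adding the two inequalities gives $\epsilon c_P(p)<0$,
which is~(c).
\end{proof}

The weights of $L$ do not vary. So by~(b), the number
$u_p=(\log k_P(p))^{\boldsymbol\cdot}$ does not depend on the plaque~$P$
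at~$p$. By (a) and~\eqref{eq:dlog},
\begin{equation}
\label{eq:edge}
(a_p-a_q)\,x_{pq}-(b_p-b_q)\,y_{pq}=u_p+u_q\qquad(p,q\in\partial P).
\end{equation}

\begin{definition}[\emph{Lines and corner points}]
For distinct $p,q\in\partial P$, put
\[
\mathcal L_{pq}=\{(a,b):(a-a_p)\,x_{pq}-(b-b_p)\,y_{pq}=-u_p\},
\qquad
R_{P,p}=R_p+\frac{u_p}{c_P(p)}\bigl(k_P(p),1\bigr).
\]
\end{definition}

By Lemma~\ref{lem:plaque}(a,c), the set $\mathcal L_{pq}$ is a line, and it
contains~$R_{P,p}$. Equation~\eqref{eq:edge} says that
$\mathcal L_{pq}=\mathcal L_{qp}$.

The signed area of a closed polygon is
$\area(z_1,\dots,z_n)=\frac12\sum\det(z_j,z_{j+1})$.

\begin{lemma}
\label{lem:triangle}
If $p,q,r\in\partial P$ are in counterclockwise order, then
\begin{equation}
\label{eq:triangle}
\area(R_{P,p},R_{P,q},R_{P,r})
=-\bigl((BC)^{\boldsymbol\cdot}\bigr)^2\,
\frac{(s_q-s_p)(s_r-s_p)(s_r-s_q)}{W_P(p)\,W_P(q)\,W_P(r)}\le0 .
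\end{equation}
\end{lemma}

\begin{proof}
Let $\partial=s\,d/ds$, so that $\partial k=-c$. Put
\[
n(s)=\frac{(\dot As+\dot B)(Cs+D)-(As+B)(\dot Cs+\dot D)}{s}.
\]
The function $\psi=\log|(As+B)/(Cs+D)|$ satisfies $\partial\psi=1/k$ and
$\dot\psi=n/k$, whence $\dot k=n\,\partial k-k\,\partial n$. It follows that, at
$s=s_p$,
\[
kb_p-a_p=n,\qquad u_p=\frac{\dot k+a_p\,\partial k}{k}=b_p\,\partial k-\partial n .
\]
For $(a,b)=R_{P,p}$, these identities say that $F_p(s)=n(s)+a-bk(s)$ has a
double zero at~$s_p$. Thus $F_p=\kappa_p(s-s_p)^2/s$ for some
number~$\kappa_p$.

On the span of $s,1,s^{-1}$, consider the functional
$\Theta(\alpha s+\beta+\delta s^{-1})=AC\delta-BD\alpha$. It vanishes on $1$
and~$k$. Since $(AD)^{\boldsymbol\cdot}=(BC)^{\boldsymbol\cdot}$, we have
$\Theta(n)=(BC)^{\boldsymbol\cdot}$. Also $\Theta((s-s_p)^2/s)=W_P(p)$. Hence
$\kappa_p=\Theta(n)/W_P(p)$.

In the basis $s,1,s^{-1}$ we have $\det(n,1,-k)=\Theta(n)$. Computing
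$\det(F_p,F_q,F_r)$ in two ways gives
\[
2\,\Theta(n)\area(R_{P,p},R_{P,q},R_{P,r})
=-2\kappa_p\kappa_q\kappa_r(s_q-s_p)(s_r-s_p)(s_r-s_q).
\]
This proves \eqref{eq:triangle} when $\Theta(n)\neq0$. If $\Theta(n)=0$, then
$F_p=F_q=F_r=0$, and the three corner points coincide.
\end{proof}

Put $Q_P(p,q)=\area(R_p,R_q,R_{P,q},R_{P,p})$, so that $Q_P(q,p)=-Q_P(p,q)$.
For $p,q,r\in\partial P$, expanding the determinants gives
\begin{equation}
\label{eq:split}
\area(R_p,R_q,R_r)=\area(R_{P,p},R_{P,q},R_{P,r})+Q_P(p,q)+Q_P(q,r)+Q_P(r,p).
\end{equation}

\begin{lemma}
\label{lem:edge}
Let $p,q\in\partial P$.
\begin{itemize}
\item[(a)] If $pq$ is a leaf, with $P$ on its left and $P'$ on its right when
it is directed from $p$ to~$q$, then $Q_P(p,q)\le Q_{P'}(p,q)$.
\item[(b)] If $s_p<s_q$ have the same sign and
$\zeta=\bigl(\frac1{2x_{pq}},-\frac1{2y_{pq}}\bigr)$, then
\[
Q_P(p,q)\le\area(R_p,\,R_q,\,R_q+u_q\zeta,\,R_p-u_p\zeta).
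\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $z,z'\in\mathcal L_{pq}$. The points $z,z',R_{P,q},R_{P,p}$ are collinear,
so
\begin{equation}
\label{eq:swap}
Q_P(p,q)-\area(R_p,R_q,z',z)=\area(R_p,z,R_{P,p})+\area(R_q,R_{P,q},z').
\end{equation}

For (a), take $z=R_{P',p}$ and $z'=R_{P',q}$. The right-hand side
of~\eqref{eq:swap} becomes
\[
\frac{u_p^2\,\bigl(k_{P'}(p)-k_P(p)\bigr)}{2\,c_P(p)\,c_{P'}(p)}
+\frac{u_q^2\,\bigl(k_P(q)-k_{P'}(q)\bigr)}{2\,c_P(q)\,c_{P'}(q)}.
\]
The plaque $P$ follows $P'$ at $p$ and precedes it at~$q$. By
Lemma~\ref{lem:plaque}(b,c), both terms are nonpositive.

For (b), take $z=R_p-u_p\zeta$ and $z'=R_q+u_q\zeta$, which lie
on~$\mathcal L_{pq}$. The right-hand side of~\eqref{eq:swap} becomes
\[
-\sum_{j\in\{p,q\}}\frac{u_j^2}{4\,c_P(j)}
\Bigl(\frac1{x_{pq}}+\frac{k_P(j)}{y_{pq}}\Bigr).
\]
This is nonpositive, since $x_{pq}$, $y_{pq}$, $c_P(p)$, and $c_P(q)$ all have
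the sign of~$-s_p$.
\end{proof}

\section{An area inequality}
\label{sec:area}

\begin{definition}[\emph{Area of a pair of tangent vectors}]
Let $v$ and $w$ be arbitrary tangent vectors at $g$ and~$h$. Choose points
$p_\pm$ with $s_{p_-}<0<s_{p_+}$, and let
$J=[p_+,\gamma p_+]\cup[\gamma p_-,p_-]$, oriented by increasing~$s$. Define
\[
\A_\gamma(v,w)=\frac12\int_J(a\,db-b\,da)+\frac12\det(\tau,R_{p_-}-R_{p_+}).
\]
\end{definition}

By~\eqref{eq:zygmund}, the functions $a$ and $b$ have finite
$\frac32$-variation on~$J$. So the integral exists in the sense of
Young~\cite{young}. Thus $\A_\gamma(v,w)$ is the limit of the signed areas of
the polygons $(R_p)$, where $p$ runs counterclockwise through finer and finer
finite subsets of $J$ containing its four endpoints.

The relation $R_{\gamma p}=R_p+\tau$ shows that $\A_\gamma$ does not depend
on~$p_\pm$. Clearly
\begin{equation}
\label{eq:antisym}
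\A_\gamma(w,v)=-\A_\gamma(v,w).
\end{equation}
Moreover $\A_\gamma(v,w)$ is continuous in $(h,w)$. Indeed, uniform convergence
with bounded $\frac32$-variation implies convergence in $\frac74$-variation,
and Young's inequality applies.

\begin{proposition}
\label{pr:rational}
Let $L$ be a weighted multicurve with $i(\gamma,L)>0$, and let $w=dE_L(v)$. Let
$p,q,r\in\partial P$ be endpoints of leaves, in counterclockwise order. Then
\[
\A_\gamma(v,w)\le\area(R_{P,p},R_{P,q},R_{P,r}).
\]
\end{proposition}

\begin{proof}
Choose a leaf $e$ crossing the axis of $\gamma$ such that $P$ lies between $e$
and~$\gamma e$. Let $p_\pm$ be its endpoints. For small $\delta>0$, consider
the leaves between $e$ and~$\gamma e$, inclusive, whose Euclidean diameter in
the coordinate $s$ is at least~$\delta$. Their endpoints form a finite set
$\mathcal V\subset J$, which contains $p,q,r$.

Distinct leaves are a definite hyperbolic distance apart, so distinct points of
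$\mathcal V$ are at least $\delta/C$ apart. By cocompactness, every half-plane
contains a leaf within bounded distance of any given point on its boundary
geodesic. Hence consecutive points of $\mathcal V$ in either component of $J$
are at most $C\delta$ apart. Here and below, $C$ denotes constants independent
of~$\delta$.

A leaf of diameter less than $\delta$ has no point of $\mathcal V$ beneath it,
so it misses the interior of the ideal polygon with vertex set~$\mathcal V$. We
can therefore triangulate this polygon so that every triangle lies in a plaque
and $pqr$ is one of the triangles.

Apply~\eqref{eq:edge} to the three sides of a triangle and solve for the~$u_j$.
By~\eqref{eq:zygmund} and the bi-H\"older property, we get
$|u_j|\le C\log(1/\delta)$ for all $j\in\mathcal V$.

Now add the identities~\eqref{eq:split} over all triangles. The left-hand sides
add up to the area of the polygon $(R_j)_{j\in\mathcal V}$, which tends to
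$\A_\gamma(v,w)$ as $\delta\to0$. The right-hand sides contain four kinds of
terms.
\begin{itemize}
\item Each triangle contributes a nonpositive area, by
Lemma~\ref{lem:triangle}.
\item The two terms of an interior edge cancel if the edge is not a leaf. If it
is a leaf, their sum is nonpositive by Lemma~\ref{lem:edge}(a).
\item The terms $Q_P$ are invariant under~$\gamma$. So the sides $e$ and
$\gamma e$ together contribute as an interior leaf does.
\item Every other side joins consecutive points of $\mathcal V$ in a component
of~$J$. Let $\Delta s$ and $\Delta t$ be the increments of $s$ and $t$ along
it. The quadrilateral in Lemma~\ref{lem:edge}(b) lies in a rectangle with sides
$C|\Delta s|\log(1/\delta)$ and $C|\Delta t|\log(1/\delta)$. So these sides
together contribute at most $C\delta\log^2(1/\delta)$.
\end{itemize}
Keep the term of the triangle $pqr$, discard the other nonpositive terms, and
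let $\delta\to0$.
\end{proof}

\begin{proposition}
\label{pr:area}
Let $L\in\ML$ be nonzero, and let $h=E_Lg$ and $w=dE_L(v)$. Then
$\A_\gamma(v,w)\le0$ whenever $i(\gamma,L)>0$. If equality holds for a set of
such $\gamma$ whose pairs $(\gamma^-,\gamma^+)$ are dense in
$\partial\Gamma\times\partial\Gamma$, then $v=0$.
\end{proposition}

\begin{proof}
Choose weighted multicurves $L_n\to L$. Then $dE_{L_n}(v)\to w$, and the
inequality follows from Proposition~\ref{pr:rational} by continuity.

For each~$n$, choose three leaf endpoints on a plaque of~$L_n$. The group
$\Gamma$ acts cocompactly on triples of distinct points of~$\partial\Gamma$. So
we may assume that these triples converge to a triple of distinct
points~$p_1,p_2,p_3$. Let $G$ be the M\"obius map, varying with the
deformation, that carries the positions of $p_1,p_2,p_3$ for $g$ to their
positions for~$h$. The M\"obius maps of the chosen plaques converge to~$G$,
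together with their first variations.

Suppose that $\A_\gamma(v,w)=0$ and that $\gamma$ fixes none of the~$p_j$. As
$n\to\infty$, the numerator of the fraction in~\eqref{eq:triangle} has a
positive limit and the denominator stays bounded. Hence
$(BC)^{\boldsymbol\cdot}=0$, where $A,B,C,D$ now denote the entries of $G$ in
the coordinates attached to~$\gamma$.

We express this in a form independent of those coordinates. Let
$\xi_p\in\RR^2$ represent the position of $p$ for~$g$, and let
$\eta_p\in\RR^2$ represent the image under $G^{-1}$ of its position for~$h$.
Put
\[
\Xi(p,q)=\frac{\det(\xi_p,\eta_p)\det(\xi_q,\eta_q)}
{\det(\xi_p,\xi_q)\det(\eta_p,\eta_q)}.
\]
Then $\Xi(\gamma^-,\gamma^+)=-BC$. By density, $\dot\Xi(p,q)=0$ for all
$p\ne q$.

Since $g\ne h$, there is an interval $I\subset\partial\Gamma$ on which
$\det(\xi_p,\eta_p)\ne0$. For $p\in I$, rescale so that this determinant
equals~$1$ along the deformation, and put $X_p=\xi_p\otimes\eta_p$. For the
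nondegenerate symmetric form $\det\otimes\det$ on $\RR^2\otimes\RR^2$, all the
products $\langle X_p,X_q\rangle$ with $p,q\in I$ have zero derivative.

Every conjugacy class in $\Gamma\setminus\{1\}$ has a representative with both
fixed points in~$I$. So every geodesic length is the logarithm of a cross-ratio
of four points of~$I$. The vectors $X_p$ span $\RR^2\otimes\RR^2$: otherwise
$\eta_p$ would be a M\"obius function of $\xi_p$ on~$I$, and $g$ would
equal~$h$. It follows that $\dot X_p=\mathbf AX_p$ for a single element
$\mathbf A$ of $\mathfrak{so}(2,2)=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. Thus
the points $[\xi_p]$, $p\in I$, move by an infinitesimal M\"obius map, and their
cross-ratios are stationary. All length functions therefore have zero
derivative along~$v$, so $v=0$.
\end{proof}

\begin{theorem}
\label{th:one}
Let $L\ne0$, and let $g$ be a fixed point of $E_K\circ E_L$. Then the
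differential of $E_K\circ E_L$ at $g$ does not have the eigenvalue~$1$.
\end{theorem}

\begin{proof}
Note that $K\neq0$. Suppose that $w=dE_L(v)$ and $v=dE_K(w)$. If $\gamma$
crosses both $K$ and~$L$, then $\A_\gamma(v,w)\le0$ and $\A_\gamma(w,v)\le0$.
By~\eqref{eq:antisym}, both vanish.

The geodesics in the universal cover that cross both laminations form an open
set. It is dense, since it contains every lift of a dense orbit of the geodesic
flow. Axes of elements of $\Gamma$ are dense in this set, so
Proposition~\ref{pr:area} gives $v=0$.
\end{proof}

\section{Tropical degeneration along an earthquake path}
\label{sec:tropical}

Fix a maximal lamination~$\nu$. Given $g\in\T$ and $L\in\ML$, put
$g_t=E_{tL}g$. Let $Z(t_0,t_1)$ be the differential of $E_{(t_1-t_0)L}$
at~$g_{t_0}$, written in the coordinates~$\sigma_\nu$. It is a linear
automorphism of~$\HH(\nu)$.

We compute the limit of $Z(-t,t)$ for generic~$L$. The first step is to divide
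a trace by its tropical counterpart $e^{|t|i(\gamma,L)/2}$. In this section,
$\gamma$ is a simple closed curve.

\begin{lemma}
\label{lem:trop}
Suppose that the support of $L\in\ML$ is maximal, and use its shear
coordinates~$\sigma_L$. For $\beta\in\HH(L)$, let
$\hat\gamma(\beta)=\beta(\gamma)$ be the total mass of $\beta$ on the
geodesic~$\gamma$. Then the differential of $\ell_\gamma$ at $g_t$ tends to
$\pm\hat\gamma$ as $t\to\pm\infty$. The functionals $\hat\gamma$ span
$\HH(L)^*$.
\end{lemma}

\begin{proof}
Let $P$ be a plaque meeting the axis of~$\gamma$. Let $\mathcal P$ consist of
$P$ and the plaques separating $P$ from~$\gamma P$, in their natural order. The
axis enters and leaves each $P'\in\mathcal P$ through two sides with a common
vertex, which lies either to its left or to its right. Record this by a
sign~$\epsilon(P')$. The holonomy of $\gamma$ at $\sigma\in C(L)$ is given by
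the usual absolutely convergent product of horocyclic transports across these
plaques (see \cite{thurston-stretch}, \cite[Sections~2 and~5]{bon96},
\cite[Section~5]{bd}):
\[
\prod_{P'\in\mathcal P}
\Bigl(I+e^{\epsilon(P')\,\sigma(P,P')}N_{\epsilon(P')}\Bigr)\cdot
\begin{pmatrix}e^{\sigma(\gamma)/2}&0\\0&e^{-\sigma(\gamma)/2}\end{pmatrix},
\qquad
N_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad N_-=N_+^T .
\]
A term of its trace corresponds to an increasing sequence of an even number of
plaques with alternating signs. Therefore
\[
2\cosh(\ell_\gamma/2)=e^{\sigma(\gamma)/2}+e^{-\sigma(\gamma)/2}
+\sum_{\mathbf k}e^{\sigma(\gamma)/2-\sigma(\mathbf k)},
\]
where each $\mathbf k$ is a finite union of subarcs of~$\gamma$ with endpoints
in plaques. Any two plaques are separated by positive $L$-measure, so
$0<L(\mathbf k)<L(\gamma)=i(\gamma,L)$.

Replace $\sigma$ by $\sigma+tL$ and divide by $e^{|t|i(\gamma,L)/2}$. Dominated
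convergence gives
\[
\ell_\gamma(\sigma+tL)-|t|\,i(\gamma,L)\longrightarrow\pm\sigma(\gamma)
\qquad(t\to\pm\infty).
\]
The functions of $\sigma$ on the left are convex, so their differentials
converge as well \cite[Theorem~25.7]{rock}.

For the last assertion, take finitely many simple closed curves whose
intersection numbers determine a measured lamination. Carry $L$ by a train
track so fine that these curves hit it efficiently~\cite{ph} and that $\HH(L)$
is its space of weights~\cite{bon97b}. For $\beta\in\HH(L)$ and
small~$\varepsilon$, the weights $L+\varepsilon\beta$ define a measured
lamination. Its intersection number with each chosen curve $\gamma$ is
$i(\gamma,L)+\varepsilon\hat\gamma(\beta)$. If all the $\hat\gamma(\beta)$
vanish, this lamination equals~$L$, and so $\beta=0$.
\end{proof}

\begin{proposition}
\label{pr:limit}
For $L$ in a dense subset of~$\ML$, and for every $g\in\T$, we have
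$Z(-t,t)\to-I$ as $t\to\infty$.
\end{proposition}

\begin{proof}
By Theorem~\ref{th:shear}(b,c), the convex functions
$y\mapsto\ell_\gamma(sy)/s$ on $C(\nu)$ converge, as $s\to\infty$, to a finite
convex function~$\ell^\infty_\gamma$. The points where all the
$\ell^\infty_\gamma$ are differentiable form a residual subset of~$C(\nu)$.
Laminations with maximal support form a residual subset of~$\ML$. Hence the
laminations $L=\Hor_\nu(y)$ with maximal support, where $y$ is such a point of
differentiability, are dense in~$\ML$. Fix one of them.

Let $\alpha_\gamma(t)\in\HH(L)^*$ and $\xi_\gamma(t)\in\HH(\nu)^*$ be the
differential of $\ell_\gamma$ at $g_t$ in the coordinates $\sigma_L$
and~$\sigma_\nu$, respectively. By Lemma~\ref{lem:trop}, the two limits of
$\alpha_\gamma(t)$ as $t\to\pm\infty$ are opposite.

The two limits of $\xi_\gamma(t)$ are equal. Indeed, by
Theorem~\ref{th:eq}(c), both ends of the path $g_t$ converge to the point $[L]$
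of Thurston's boundary. By Theorem~\ref{th:shear}(c), we can write
$\sigma_\nu(g_t)=s_ty_t$ with $s_t\to\infty$ and $y_t\to y$. Convergence of
gradients of convex functions \cite[Theorem~24.5]{rock} now gives
$\xi_\gamma(t)\to d\ell^\infty_\gamma(y)$ as $t\to\pm\infty$.

Choose $\gamma_1,\dots,\gamma_N$ so that the $\hat\gamma_j$ form a basis. The
matrix of Poisson brackets $\{\ell_{\gamma_j},\ell_{\gamma_k}\}(g_t)$ can be
computed in either chart, and $\omega$ is constant in both. In the chart
$\sigma_L$, its limit is invertible. So the covectors
$d\ell_{\gamma_j}^\infty(y)$ also form a basis.

Let $\Phi_t$ be the differential of $\sigma_\nu\circ\sigma_L^{-1}$
at~$\sigma_L(g_t)$. Then $\alpha_{\gamma_j}(t)=\xi_{\gamma_j}(t)\circ\Phi_t$.
Hence $\Phi_t\to\pm\Phi$ as $t\to\pm\infty$, for some isomorphism~$\Phi$. Since
$E_{tL}$ is a translation in the coordinates~$\sigma_L$, we have
$Z(-t,t)=\Phi_t\Phi_{-t}^{-1}\to-I$.
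\end{proof}

\section{Rotation angles}
\label{sec:rotation}

Choose a basis of~$\HH(\nu)$. By Theorems~\ref{th:eq}(b) and~\ref{th:shear}(a),
there is a constant invertible skew-symmetric matrix $\Omega$ such that the
earthquake vector field of any $K\in\ML$ is $\Omega^{-1}\nabla\ell_K$.

\begin{definition}[\emph{Positive paths}]
A piecewise smooth path of matrices $Z$ with $Z^T\Omega Z=\Omega$ is
\emph{positive} if $Z'=\Omega^{-1}HZ$, where $H$ is symmetric and positive
semidefinite.
\end{definition}

By Theorem~\ref{th:shear}(b), the linearization of any left earthquake flow is
a positive path. Thus $Z(t_0,t_1)$ moves along a positive path when $t_1$
increases. It also does so when $t_0$ decreases, because
$Z\Omega^{-1}H=\Omega^{-1}(Z^{-T}HZ^{-1})Z$.

Given $Z$ with $Z^T\Omega Z=\Omega$, put $X=Z+I$ and $Y=\Omega(Z-I)$. The
matrix $X^TY=\Omega Z-Z^T\Omega$ is symmetric, and $X$ and $Y$ have no common
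kernel. So
\[
U(Z)=(X+iY)(X-iY)^{-1}
\]
is defined and unitary. It has the eigenvalue~$1$ if and only if $Z$ does, and
likewise for~$-1$. Also $U(\pm I)=\pm I$. Along a positive path,
$X^TY'-Y^TX'=2Z^THZ$, and therefore
\begin{equation}
\label{eq:positive}
-i\,U^*U'=4\,\bigl((X-iY)^{-1}\bigr)^*\,Z^THZ\,(X-iY)^{-1}\ge0 .
\end{equation}

\begin{definition}[\emph{Rotation angles}]
The \emph{rotation angles} of a path $Z$ starting at $I$ are the continuous
arguments $\varphi_1\le\dots\le\varphi_N\le\varphi_1+2\pi$ of the eigenvalues
of~$U(Z)$, all starting at~$0$.
\end{definition}

These angles are continuous functions on the universal cover of the unitary
group. So their final values depend continuously on the path, and only on its
homotopy class. By~\eqref{eq:positive} and first-order perturbation theory,
they do not decrease along a positive path. Let $\varphi_j(t_0,t_1)$ be the
final angles of the path $t\mapsto Z(t_0,t)$, $t_0\le t\le t_1$. They are
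nonnegative, and they do not decrease when the interval $[t_0,t_1]$ is
enlarged.

\begin{lemma}
\label{lem:fullturn}
If $L\ne0$, then $\varphi_j(-t,t)<2\pi$ for all $j$ and all $t>0$.
\end{lemma}

\begin{proof}
By Theorem~\ref{th:eq}(a), there is a unique $K(t)\in\ML$ with
$E_{K(t)}g_t=g_{-t}$. It depends continuously on~$t$, and $K(0)=0$. Linearize
the earthquake along $L$ from $g_{-t}$ to~$g_t$, followed by the earthquake
along $K(t)$ back to~$g_{-t}$. This gives a positive path that depends
continuously on $t$ and is constant for $t=0$.

For $t>0$, its endpoint does not have the eigenvalue~$1$, by
Theorem~\ref{th:one}. So none of its final angles lies in $2\pi\mathbb Z$.
These angles are continuous in $t$ and vanish at $t=0$, so they stay
below~$2\pi$. The angles $\varphi_j(-t,t)$ of the first part of the path are no
larger.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:halfturn}]
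First let $L$ be as in Proposition~\ref{pr:limit}. The angles $\varphi_j(-t,t)$
lie in $[0,2\pi)$, and $e^{i\varphi_j(-t,t)}\to-1$ as $t\to\infty$. So they
tend to~$\pi$. By monotonicity,
\begin{equation}
\label{eq:halfturn}
0\le\varphi_j(t_0,t_1)\le\pi\qquad\text{for all $t_0\le t_1$.}
\end{equation}
By density and Theorem~\ref{th:eq}(b), the bound~\eqref{eq:halfturn} holds for
every $L\in\ML$ and every $g\in\T$.

Now suppose that $Z(0,1)$ has the eigenvalue~$-1$. Then $\varphi_N(0,1)=\pi$.
By monotonicity and~\eqref{eq:halfturn}, we have $\varphi_N(0,t)=\pi$ for all
$t\ge1$. So the real-analytic function $t\mapsto\det(Z(0,t)+I)$ vanishes for
$t\ge1$, and hence identically. But its value at $t=0$ is~$2^N$.
\end{proof}

\section{The midpoint of an earthquake}
\label{sec:midpoint}

\begin{definition}[\emph{Midpoint map}]
For $g,h\in\T$, let $L$ be the lamination with $h=E_Lg$, and put
$\Mid(g,h)=E_{L/2}\,g$.
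\end{definition}

By Theorem~\ref{th:mess}, we have $m_+=\Mid(g_r,g_l)$.

\begin{proposition}
\label{pr:mid}
The map $\Mid$ is of class~$C^1$. At the point $(g,E_Lg)$, its differential is
\begin{equation}
\label{eq:dmid}
(v,w)\longmapsto\tfrac12\bigl(dE_{L/2}(v)+dE_{-L/2}(w)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
The linear map~\eqref{eq:dmid} depends continuously on the point, so it
suffices to prove differentiability. Let $h=E_Lg$ and $m=\Mid(g,h)$. Let
$(g_n,h_n)\to(g,h)$, at distances~$d_n$. Write $h_n=E_{L_n}g_n$ and
$m_n=\Mid(g_n,h_n)$. Then $L_n\to L$ and $m_n\to m$. It is enough to verify the
first-order expansion along a subsequence.

We may assume either that $L_n\ne L$ for all~$n$, or that $L_n=L$ for all~$n$.
In the first case, take $\varepsilon_n$, $\nu$, and $\beta$ from
Theorem~\ref{th:tangent}. In the second, take $\varepsilon_n=0$, any maximal
$\nu$ containing the support of~$L$, and any $\beta\ne0$. Identify $\T$
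with~$C(\nu)$.

In the first case, $\ell_L$ is linear, so the functions
$(\ell_{L_n}-\ell_L)/\varepsilon_n$ are convex. Their gradients therefore
converge to that of~$\ell_\beta$, uniformly on compact sets. So in both cases,
the earthquake vector field of $L_n$ equals $L+\varepsilon_n(\beta+o(1))$,
uniformly on compact sets. Integrating from $m_n$ for the times $\pm\frac12$,
we get
\[
h_n-m_n=\tfrac12L+\varepsilon_n\bigl(\tfrac12\beta+o(1)\bigr),\qquad
m_n-g_n=\tfrac12L+\varepsilon_n\bigl(\tfrac12\beta+o(1)\bigr).
\]
Since $h-g=L$ and $\beta\ne0$, the sum of these equations shows that
$\varepsilon_n=O(d_n)$. Their difference then gives
\[
m_n-m=\tfrac12\bigl((g_n-g)+(h_n-h)\bigr)+o(d_n).
\]
This agrees with~\eqref{eq:dmid}, because $E_{\pm L/2}$ are translations in
these coordinates.
\end{proof}

\section{Comparing the future metric with the past lamination}
\label{sec:inequality}

We recall the geometric picture from~\cite{mess}; see also~\cite{bonsante-seppi}.
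Anti-de Sitter space is the quadric $\langle x,x\rangle=-1$ in~$\RR^{2,2}$. Its
universal cover is conformal to the product of an open hemisphere and a time
axis. Graphs of $1$-Lipschitz functions on the hemisphere are achronal, and
each timelike geodesic meets such a graph exactly once. Spacelike planes are
graphs of this kind. The length of a Lipschitz curve $x$ on such a graph is
$\int\langle x',x'\rangle^{1/2}$.

The limit curve of a spacetime is represented by null vectors $x_p$,
$p\in\partial\Gamma$, with $\langle x_p,x_q\rangle<0$ for $p\ne q$. The
universal cover of the spacetime is the domain $\mathcal D$ defined by
$\langle x,x_p\rangle<0$ for all~$p$. No point of $\mathcal D$ is causally
related to the limit curve. The future boundary $\partial_+\mathcal D$ is the
graph of a $1$-Lipschitz function~$f_0$, and it is a disk bounded by the limit
curve. Each support plane of the past boundary of the convex hull has the form
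$n^\perp$ with $n\in\partial_+\mathcal D$. For the support planes through a
leaf of weight~$\theta$, the points $n$ form a spacelike geodesic segment of
length~$\theta$.

\begin{proposition}
\label{pr:ineq}
Every spacetime in $\GH$ satisfies $i(K,L_-)\le\ell_K(m_+)$ for all $K\in\ML$.
\end{proposition}

\begin{proof}
The Fuchsian case is trivial. In the other cases, $g_r$ is a fixed point of
$E_{2L_-}\circ E_{2L_+}$, and it is nondegenerate by Theorem~\ref{th:one}. So
it persists when $L_+$ and $L_-$ are perturbed. By Theorem~\ref{th:mess} and
continuity, we may therefore assume that $L_\pm$ are weighted multicurves. We
may also assume that $K$ is a closed curve $\gamma$ with $i(\gamma,L_-)>0$.

\emph{Step 1: pushing a curve to $\partial_+\mathcal D$.}
Take a point $x$ on the intrinsic axis of $\gamma$ in the future boundary of
the convex hull. The segment of this axis from $x$ to $\gamma^nx$ has length
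$n\,\ell_\gamma(m_+)$, and it meets finitely many plaques. Let their planes be
the graphs of $f_1,\dots,f_k$, and let $\Sigma_j$ be the graph of
$\min(f_0,\dots,f_j)$. The segment lies in~$\Sigma_k$, and
$\Sigma_0=\partial_+\mathcal D$.

Define $\pi_j\colon\Sigma_j\to\Sigma_{j-1}$ as follows. A point of $\Sigma_j$
on the $j$th plane moves to the future, along the normal geodesic to that
plane, until it meets~$\Sigma_{j-1}$. All other points stay fixed. This map is
locally Lipschitz. In normal coordinates based on a spacelike plane, the metric
is $-dr^2+\cos^2r\cdot g_{\mathbb H^2}$. So $\pi_j$ does not increase lengths.

Let $\mathcal K$ be the intersection of $\partial_+\mathcal D$ with the causal
future of~$x$. It is compact, since $x\in\mathcal D$. Applying
$\pi_1\circ\dots\circ\pi_k$ to our segment, we obtain a curve on
$\partial_+\mathcal D$ from $\mathcal K$ to $\gamma^n\mathcal K$ of length at
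most $n\,\ell_\gamma(m_+)$.

\emph{Step 2: bands.}
Let $e$ be a leaf of the lift of~$L_-$, with endpoints $p,q$ and
weight~$\theta$. Let $n_u$, $0\le u\le\theta$, be the corresponding segment,
parametrized by arclength. It is orthogonal to $x_p$ and~$x_q$. For each~$u$,
the rays $n_u+\RR_{\ge0}\,x_p$ and $n_u+\RR_{\ge0}\,x_q$ form a broken line in
$\partial_+\mathcal D$ from $p$ to~$q$. These lines sweep out a band $B_e$ that
separates the disk $\partial_+\mathcal D$. The induced metric on $B_e$
is~$du^2$. So a curve that crosses $B_e$ has length at least $\theta$ in the
interior of the band.

An interior point of $B_e$ is orthogonal to $x_{p'}$ only if $p'$ is an
endpoint of~$e$. Distinct leaves have no common endpoint, so distinct bands
have disjoint interiors.

\emph{Step 3: counting crossings.}
The leaves that cross the axis of $\gamma$ form finitely many orbits
under~$\gamma$. Representatives $e$ of these orbits have total weight
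$i(\gamma,L_-)$. The closure of such a band $B_e$, including $p$ and~$q$,
misses the hyperplanes~$x_{\gamma^\pm}^\perp$. The elements $\gamma^{\pm1}$ act
proximally on~$\RR^{2,2}$. Hence $\gamma^jB_e$ shrinks to the point
$\gamma^\pm$ as $j\to\pm\infty$.

It follows that there is a $j_0$, independent of~$n$, such that $\gamma^jB_e$
separates $\mathcal K$ from $\gamma^n\mathcal K$ whenever $j_0\le j\le n-j_0$.
By Steps 1 and~2,
\[
n\,\ell_\gamma(m_+)\ge(n-2j_0)\,i(\gamma,L_-).
\]
Divide by $n$ and let $n\to\infty$.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Theorems~\ref{th:eq}(a) and~\ref{th:mess}, the map $(g_l,L_-)$ identifies
$\GH$ with $\T\times\ML$, and $g_r=E_{2L_-}g_l$. The map in the theorem becomes
\[
\Psi(g,L)=(\Psi_L(g),L),\qquad \Psi_L(g)=\Mid(E_{2L}\,g,\,g).
\]

\emph{The map $\Psi$ is a local homeomorphism.}
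By Proposition~\ref{pr:mid}, each $\Psi_L$ is of class~$C^1$, and
\[
d\Psi_L=\tfrac12\,dE_{-L_+}\circ\bigl(dE_{2L_+}\circ dE_{2L}+I\bigr).
\]
This expression is jointly continuous in $(g,L)$. Choose a maximal lamination
$\nu$ containing the support of~$L$. In the coordinates~$\sigma_\nu$, we have
$dE_{2L}=I$. By Theorem~\ref{th:halfturn}, the matrix $dE_{2L_+}+I$ is
invertible. So $d\Psi_L$ is invertible. The inverse function theorem with a
continuous parameter now shows that $\Psi$ is a local homeomorphism.

\emph{Its image lies in $\mathcal U$.}
The image is open. So if it contains $(m,L)$, it contains
$(m,(1+\varepsilon)L)$ for some $\varepsilon>0$. Proposition~\ref{pr:ineq},
applied to the latter pair, shows that $m$ strictly dominates~$L$.

\emph{It is proper as a map to $\mathcal U$.}
Consider a sequence of spacetimes along which
$(m_+,L_-)\to(m,L)\in\mathcal U$. If the laminations $L_+$ stay bounded, then
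$g_l=E_{L_+}m_+$ stays bounded, and a subsequence converges. Otherwise, pass to
a subsequence along which $\ell_{L_+}(m_+)\to\infty$ and
$L_+/\ell_{L_+}(m_+)\to K$. Then $\ell_K(m)=1$. By Theorems~\ref{th:mess}
and~\ref{th:eq}(c),
\[
\ell_{L_+}(m_+)=\ell_{L_+}(g_l)\le\ell_{L_+}(m_-)+i(L_+,L_-).
\]
Divide by $\ell_{L_+}(m_+)$ and apply Theorem~\ref{th:diallo}. In the limit we
get $\ell_K(m)=1\le i(K,L)$, which contradicts $(m,L)\in\mathcal U$.

A proper local homeomorphism from a manifold to the connected manifold
$\mathcal U$ is a covering. Since $\Psi_0$ is the identity, the fiber over
$(m,0)$ is a single point. So $\Psi$ is a homeomorphism onto~$\mathcal U$. Each
$\Psi_L$ is then an injective $C^1$ map with invertible differential, and its
image is the set of metrics that strictly dominate~$L$.
\end{proof}

\begin{remark}
Fix $m_+=m$. Theorem~\ref{th:main} says that $L_+\mapsto L_-$ is a
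homeomorphism from $\ML$ onto the bounded open set of laminations strictly
dominated by~$m$. Thus bending the future boundary without limit bends the past
boundary only by a bounded amount.
\end{remark}

\end{document}
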